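# Gaussian fluctuations in Weyl's law and localized eigenfunctions for Liouville quantum gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the second term in Weyl's law for Liouville quantum gravity for every $\gamma\in(0,2)$. It has order $\sqrt\lambda$ and is a nondegenerate white noise with respect to the Liouville measure. This answers a question of Berestycki and Wong and disproves their Pólya conjecture. We also prove that quantum unique ergodicity fails almost surely for $\gamma>\sqrt6-\sqrt2$, a range that includes pure gravity. Polynomially many eigenfunctions are localized, and every Dirac mass is a quantum limit.

## 1. Introduction

Fix $\gamma\in(0,2)$ and put $Q=2/\gamma+\gamma/2$. Let $h$ be a zero-boundary Gaussian free field (GFF) on a bounded domain $D\subset\mathbb C$, and let $\mu=\mu_h=\lim \epsilon^{\gamma^2/2}e^{\gamma h_\epsilon}dz$ be its Liouville measure. Berestycki, Sheffield and Sun [BSS] proved that $\mu$ determines $h$, so that it carries all the geometry of the surface. Berestycki and Wong [BW] asked how this geometry appears in the spectrum.

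For open $U\subset D$, consider the eigenvalue problem of Liouville Brownian motion,
$$-\tfrac12\Delta\phi=\lambda\,\phi\,\mu,\qquad \phi\in H^1_0(U).$$
Let $N_U(\lambda)$ count the eigenvalues $\lambda_n\le\lambda$, and let $H_U(t)=\sum e^{-t\lambda_n}$.

### Previous results

Berestycki and Wong proved, for simply connected $D$, that
$$\lambda^{-1}N_D(\lambda)\to c_\gamma\mu(D),\qquad \lambda^{-1}H_D(1/\lambda)\to c_\gamma\mu(D),\qquad c_\gamma=\frac1{\pi(2-\gamma^2/2)},\tag{1.1}$$
in probability, with no rate. Berestycki and Klein [BK] showed that the second term of the *expected* heat trace of a whole-plane field is a boundary term $t^{-1+\Delta+o(1)}$, where $\Delta$ is the KPZ exponent of the boundary. They left open whether this holds for a single sample. Cai [C] proved simplicity of the spectrum, and Wong [W] showed that the spectrum is not discrete at $\gamma=2$. See [B] for a survey.

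Section 1.2 of [BW] asks for the order of $N_D(\lambda)-c_\gamma\lambda\mu(D)$ and reports numerical evidence of Gaussian deviations. It conjectures the Pólya inequality $N_D(\lambda)\le c_\gamma\lambda\mu(D)$ for all $\lambda$. By analogy with quantum unique ergodicity [RS], it also conjectures that eigenfunctions equidistribute.

### New results

Call an open set *tame* if its boundary has upper Minkowski dimension less than $1+\gamma^2/8$. Lipschitz domains are tame. In KPZ terms the condition is $\Delta>1/2$. Given $h$, let $\mathcal W$ be a Gaussian white noise with intensity $\mu$. *Stable* convergence means convergence in law jointly with every random variable determined by $h$.

**Theorem A.** For every $\gamma\in(0,2)$ there is $\sigma_\gamma\in(0,\infty)$ such that, as $\lambda\to\infty$,
$$\frac{N_U(\lambda)-c_\gamma\lambda\mu(U)}{\sqrt\lambda}\longrightarrow\sigma_\gamma\mathcal W(U)$$
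stably, and jointly for any finite family of tame sets $U\subset D$. The case $U=D$ is allowed. The same holds for $H_U(1/\lambda)$, with another constant in $(0,\infty)$.

**Corollary.** Let $U$ be tame and nonempty. Almost surely the ratio in Theorem A has $\limsup=+\infty$ and $\liminf=-\infty$, and $N_U(\lambda)=c_\gamma\lambda\mu(U)+O(\lambda^{3/4+\epsilon})$ for every $\epsilon>0$.

Thus the Pólya conjecture fails with probability one. Stable convergence survives absolutely continuous changes of law, so Theorem A also holds in the setting of [BK]. For tame domains, their boundary term is smaller than the fluctuations of a single sample.

**Theorem B.** Let $D$ be tame and $\gamma>\sqrt6-\sqrt2\approx1.035$, that is, $Q^2<6$. For every $\epsilon>0$ there is $\kappa>0$ with the following property. For each nonempty open $O\subset D$, with probability tending to one as $\lambda\to\infty$, there are at least
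$$\lambda^{(6-Q^2)/4-\epsilon}$$
disjoint discs $B\subset O$ of radius at most $\lambda^{-1/2}$, each having an $L^2(\mu)$-normalized eigenfunction $\phi$ of $D$, with eigenvalue at most $\lambda$, such that $\int_B\phi^2d\mu\ge1-\lambda^{-\kappa}$.

Consequently, almost surely, for every $x\in\overline D$ there are normalized eigenfunctions with eigenvalues tending to infinity and $\phi^2\mu\to\delta_x$ weakly.

For pure gravity, $\gamma=\sqrt{8/3}$, the exponent $(6-Q^2)/4$ is $11/24$.

Theorem B rules out quantum unique ergodicity in its usual sense, which allows no exceptional subsequence. The conjecture in [BW] is stated for convergence in probability along deterministic indices, and that weaker statement remains open. We also do not decide whether the spectrum determines $h$.

### Method

Cutting the surface along a line changes $N(\lambda)$ by much less than $\sqrt\lambda$. The counting function is therefore additive at the scale of its fluctuations, and renewal theory applies. For finitely ramified random fractals, where cuts have finite rank, this strategy appears in [CCH]. Our cutting estimate combines ideas of Luecking [L] with the spectral shift bound of [CHN, HS].

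For Theorem B we use baby universes [JM]: small surfaces attached by long necks. A mode whose net flux through the neck nearly vanishes is almost decoupled from the rest of the surface. As in Hassell's work on the stadium [H], we pass from such modes to true eigenfunctions by varying a parameter.

## 2. Conventions and standard facts

By scaling, assume $\overline D\subset\mathbb D$, the unit disc. Put $\mathcal E(u)=\frac12\int|\nabla u|^2$, and let $G_U$ be the Dirichlet Green function of $-\frac12\Delta$. Sobolev functions are taken quasi-continuous.

A finite measure $m$ is *admissible* if $m(B(x,t))\le Ct^c$ for some $C,c>0$. Then $G_U$ defines a Hilbert–Schmidt operator on $L^2(m)$, with bounded continuous images, whose eigenvalues are the $1/\lambda_n$. The count $N_U(\lambda)$ is the largest dimension of a subspace of $H_0^1(U)$ on which $\mathcal E(u)\le\lambda\int u^2dm$. Call $m$ *$K$-regular* on $\Omega$ if
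$$K^{-1}t^K\le m(B(x,t))\le Kt^{1/K}\quad\text{whenever }B(x,t)\subset\Omega .$$

Put
$$\zeta(a)=\gamma Qa-\tfrac12\gamma^2a^2-2=(a-1)(2-\gamma^2a/2).$$
Then $\zeta>0$ on $(1,4/\gamma^2)$. The inequality $\zeta(\frac12)=-1+\gamma^2/8>-1$ is what makes cuts cheap.

We use the following standard facts [BP, RV].

- For $0<a<4/\gamma^2$, $\mathbb E\mu(B(x,t))^a\le Ct^{\zeta(a)+2}$, and masses of discs have all negative moments. Almost surely $\mu$ is admissible, charges no given line, and is $K$-regular on each relatively compact subdomain for some random $K$. For small $c$, the constant in the admissibility bound has finite mean.
- The pullback of $\mu_h$ by $y\mapsto z+ty$ is $t^{\gamma Q}\mu_{h(z+t\,\cdot)}$. Pulling back preserves the spectrum. Also $\mu_{h+\varphi}=e^{\gamma\varphi}\mu_h$ for continuous $\varphi$.
- Let $h^*$ have covariance $-\log|x-y|$ on $\mathbb D$. On $D$ it is $h$ plus an independent harmonic function. If $B(z,t)\subset\mathbb D$, the circle average $h_t^*(z)$ has variance $\log(1/t)$, and $h^*(z+t\,\cdot)-h^*_t(z)$ is a copy of $h^*$ independent of that average.
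- (Cameron–Martin.) Shifting $h$ or $h^*$ by a compactly supported $\varphi\in H^1$ has density $\exp((h,\varphi)_\nabla-\frac12\|\varphi\|_\nabla^2)$, where $\|\varphi\|_\nabla^2=\frac1{2\pi}\int|\nabla\varphi|^2$.

The *Whitney squares* of an open set $V$ are the maximal open dyadic squares $W$ with $B(o_W,3\ell_W)\subset V$. Here $o_W$ is the centre and $\ell_W$ the side length.

## 3. Three deterministic lemmas

In this section $m$ is admissible.

**Lemma 1.** Let $V\subset U$ be open with $\operatorname{diam}U\le2$, and suppose the Whitney squares $W$ of $V$ carry all of $m|_U$. Put $\mathsf K=G_U-G_V$ on $L^2(m)$. For $0<s<1$,
$$\operatorname{tr}\mathsf K^s\le C_s\sum_W\big(m(W)\log(2/\ell_W)\big)^s,\tag{3.1}$$
$$\int_0^\infty\big(N_U(\lambda)-N_V(\lambda)\big)^{1/s}\frac{d\lambda}{\lambda^2}\le(\operatorname{tr}\mathsf K^s)^{1/s}.\tag{3.2}$$

*Proof.* The nonzero eigenvalues of $\mathsf K$ are those of the form $\int u^2dm$ on the $\mathcal E$-orthogonal complement of $H^1_0(V)$ in $H_0^1(U)$. Functions in this complement are harmonic in $V$. The form is the sum of the forms $\int_Wu^2dm$.

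Let $\mathcal E(u)=1$. Since $u(o_W)$ is a circle average, $u(o_W)^2\le C\log(2/\ell_W)$, and the same bound holds on $W$. If $u$ vanishes to order $j$ at $o_W$, which is $2j-1$ linear conditions, its power series gives $|u|\le C2^{-j}$ on $W$. So the $j$th eigenvalue of the form on $W$ is at most $C2^{-j}m(W)\log(2/\ell_W)$. Now (3.1) follows from $\operatorname{tr}(\sum A_i)^s\le\sum\operatorname{tr}A_i^s$ for positive operators [M].

For (3.2), add the rank-one spectral components of $\mathsf K$, with eigenvalues $\kappa_j$, to $G_V$ one at a time. The $j$th step changes the number of eigenvalues above $\tau=1/\lambda$ by $0$ or $1$. The integral of this change in $\tau$ is at most $\kappa_j$, so its $L^{1/s}(d\tau)$ norm is at most $\kappa_j^s$. Apply Minkowski's inequality and Fatou's lemma. ∎

The next lemma needs no averaging in $\lambda$.

**Lemma 2.** Let a compact set $\Gamma$ be covered by open discs $B_1,\dots,B_n$ with $2^kB_i\Subset U$. Suppose that for each $i$,
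$$\lambda\sup_x\int G_{2^kB_i}(x,y)\,m(dy)\le\delta\le\tfrac12 .$$
There is a constant $C_0=C_0(U,m)$ such that, if $\eta=C_0\lambda(2\delta)^k<1$, then
$$N_U(\lambda)\le N_{U\setminus\Gamma}\big(\lambda(1-\eta)^{-2}\big)+Cnk^2\log(1/\delta).$$

*Proof.* Let $E$ be spanned by the eigenfunctions with $\lambda_j\le\lambda$, and let $T\phi_j=(\lambda_j/\lambda)\phi_j$. On a disc $B\Subset U$, each $v\in E$ is a harmonic function plus $\lambda G_B(Tv)$. By imposing $C\log(1/\delta)$ vanishing conditions at the centre, we make the harmonic part at most $\delta\sup_B|v|$ on $\frac12B$.

Impose these conditions on $v=T^lu$ and $B=2^jB_i$, for $0\le l<k$, $1\le j\le k$ and all $i$. On the resulting subspace $E'$,
$$\sup_{B/2}|T^lu|\le\delta\big(\sup_B|T^lu|+\sup_B|T^{l+1}u|\big).$$
If $\|u\|_{L^2(m)}=1$, then $\|T^lu\|_\infty\le C\lambda$, because $T^lu=\lambda G_UT^{l+1}u$. Iterating gives $|u|\le b:=C\lambda(2\delta)^k$ on every $B_i$.

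The function $\tilde u=\operatorname{sgn}(u)(|u|-b)_+$ belongs to $H_0^1(U\setminus\Gamma)$. It has energy at most $\lambda$ and norm at least $1-\eta$. The map $u\mapsto\tilde u$ is odd and continuous into $L^2(m)$. Put $\lambda'=\lambda(1-\eta)^{-2}$. If $\dim E'>N_{U\setminus\Gamma}(\lambda')$, the Borsuk–Ulam theorem gives a $\tilde u$ orthogonal to all eigenfunctions of $U\setminus\Gamma$ with eigenvalue at most $\lambda'$. This contradicts the bound on its Rayleigh quotient. ∎

**Lemma 3.** Let $m$ be $K$-regular on a bounded open set $\Omega$. Let $v$ be a bounded continuous solution of $-\frac12\Delta v=\omega vm$ there, where $\omega\in\mathbb C$ and $|\omega|\le1$. For compact $F\subset\Omega$,
$$\sup_F|v|^2\le C(K,\Omega,F)\int_\Omega|v|^2dm .$$

*Proof.* Let $d$ denote distance to $\partial\Omega$, and let $x$ maximize $d^K|v|$. For $\theta\le1/4$ we have $|v|\le2^K|v(x)|$ on $B(x,\theta d(x))$. On that disc, $v$ is a harmonic function plus a Green potential of size at most $C\theta^{1/K}|v(x)|$. Its oscillation on $B(x,\theta^2d(x))$ is thus at most $C(\theta+\theta^{1/K})|v(x)|$. For a small fixed $\theta$ this is at most $|v(x)|/2$. Hence
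$$\int_\Omega|v|^2dm\ge c\,d(x)^K|v(x)|^2\ge c'\sup(d^K|v|)^2.\qquad∎$$

## 4. The mean for a finite-range field

### Setup

Let $\varkappa$ be smooth, radial, nonnegative and positive definite, supported in $B(0,1/2)$, with $\varkappa(0)=1$. Let $(X_t)$ be the Gaussian field with independent increments in $t$ and covariance $\int_0^t\varkappa(e^u(x-y))\,du$. Put $X=X_\infty$ and
$$\mu^X=\lim_{t\to\infty}e^{\gamma X_t-\gamma^2t/2}dx.$$
This is a constant multiple of the circle-average measure $\mu_X$, and it satisfies the moment bounds of Section 2. The spectral density of $X$ is comparable to $(1+|\omega|^2)^{-1}$, so its Cameron–Martin space is $H^1(\mathbb R^2)$.

For $f\in C^1(\mathbb C)$ and a square $S$, let $N_S(f)$ denote **either** the number of eigenvalues at most $1$ of $(S,e^f\mu^X)$, **or** the sum $\sum e^{-\lambda_n}$. We treat both cases together. Changing the spectral parameter to $\lambda$ amounts to adding $\log\lambda$ to $f$.

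Let $S_0=(0,1)^2$; we omit the subscript $S_0$. Let $\mathcal D_k$ be its dyadic subsquares of side $2^{-k}$. Let $\mathbb E_k$ be conditional expectation given $\mathcal F_k=\sigma(X_t:t\le k\log2)$. For $S=z_S+e^{-t}S_0$, put
$$f_S(y)=(f+\gamma X_t)(z_S+e^{-t}y)-\gamma Qt .$$
Given the field up to time $t$, the pullback of $e^f\mu^X$ is $e^{f_S}$ times an independent copy of $\mu^X$. So every estimate for $S_0$ applies conditionally to $S$, with $f_S$ in place of $f$.

Write $M=e^{f(0)}$. For a deterministic functional $F$, the notation $F\lesssim M^a$ means that for some $C$ and all $f$,
$$|F(f)|\le CM^a\exp\big(C\sup_{B(0,C)}|\nabla f|\big).$$

Suppose $V_S$, $S\in\mathcal D_k$, depends only on the fields $X_t|_{\overline S}$, and $\mathbb E_kV_S=0$. Given $\mathcal F_k$, families of these variables are independent when their squares do not touch. Colour the squares with four colours. The von Bahr–Esseen, Marcinkiewicz–Zygmund and Rosenthal inequalities then give
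$$\Big\|\sum V_S\Big\|_r\le C\Big(\sum\|V_S\|_r^{r\wedge2}\Big)^{1/(r\wedge2)}\qquad(r\ge1),\tag{4.1}$$
$$\Big\|\sum V_S\Big\|_p\le C\Big\|\sum\mathbb E_kV_S^2\Big\|_{p/2}^{1/2}+C\Big(\sum\mathbb E|V_S|^p\Big)^{1/p}\qquad(p\ge2).\tag{4.2}$$

Let $L_j$ be independent copies of $\gamma X_{\log2}-\gamma Q\log2$. For $S\in\mathcal D_k$,
$$f_S\overset d=f(z_S+2^{-k}\cdot)+A_k+Z_k,\qquad A_k=\sum_{j=1}^kL_j(0),\quad Z_k=\sum_{j=1}^k\big(L_j(2^{-j}\cdot)-L_j(0)\big).\tag{4.3}$$
Here $\mathbb Ee^{aA_k}=2^{-k(\zeta(a)+2)}$. If each $L_j$ is tilted by $e^{aL_j(0)}$, the $L_j$ remain i.i.d. smooth Gaussian fields. Under any such tilt, $Z_k$ converges in $C^1_{\rm loc}$ to a limit $Z$. Moreover $\sup_k\sup_{B(0,C)}|\nabla Z_k|$ has all exponential moments, since it is at most $\sum2^{-j}\sup_{B(0,C)}|\nabla L_j|$.

**Lemma 4.** Let $0\le F\lesssim M^a$. Uniformly in $k$:

(a) $\mathbb EF(f_S)\lesssim2^{-k(\zeta(a)+2)}M^a$ for $S\in\mathcal D_k$.

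(b) If $a\ge1$, $1<r\le2$ and $ar<4/\gamma^2$, then $\|\sum_{\mathcal D_k}F(f_S)\|_r\lesssim2^{-ck}M^a$. Here $c=0$ if $a=1$, and $c>0$ if $a>1$.

*Proof.* Part (a) follows from (4.3) by tilting. For (b), the mean is $\lesssim 2^{-k\zeta(a)}M^a$. Apply $\mathbb E_{j+1}-\mathbb E_j$ to the sum and group terms by their ancestor in $\mathcal D_j$. By (4.1) and two applications of (a), this increment has norm
$$\lesssim2^{-(k-j)\zeta(a)}\,2^{-j\zeta(ar)/r}M^a.$$
Sum over $j<k$. ∎

### The cost of one cut

Let $\xi(f)\ge0$ be $N(f)$ minus the sum of $N_S(f)$ over the $J^2$ congruent subsquares of $S_0$. We take $J=2$, except in one step of Proposition 6 where $J=3$ is also used. Define $\xi_S$ similarly.

**Lemma 5.** There are $q\in(1,4/\gamma^2)$, $p\in(2,3)$ and $\varepsilon>0$, with $p(\frac12+2\varepsilon)\le q$ and $\zeta(\frac12-2\varepsilon)>-1$, such that
$$\mathbb EN\lesssim M^a\quad(1<a\le q),\qquad\qquad\|\xi\|_p\lesssim M^a\quad(|a-\tfrac12|\le2\varepsilon).$$

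*Proof.* The heat trace is $\int_0^\infty N(f+\log u)e^{-u}du$ in terms of the counting function. By Minkowski's inequality it suffices to treat the latter. Let $\mathsf K$ be the operator of Lemma 1 for the cut, and put $Y=(\operatorname{tr}\mathsf K^s)^{1/s}$.

*Step 1: $\|Y\|_q\lesssim M$ for some $s<1/2$ and $q>1$.* By monotonicity we may take $f=0$. Put $r=q/s>2$, and let $\Sigma_k=\sum\mu^X(W)^s$, over the Whitney squares of side $2^{-k}$ of the cut square. By (3.1) it suffices to show that $\|\Sigma_k\|_r$ decays exponentially.

These squares lie in $O(2^j)$ members of $\mathcal D_j$, with $O(2^{k-j})$ in each. Jensen's inequality and Lemma 4(a) give $\mathbb E\Sigma_k\le C2^{-k(\zeta(s)+1)}$. Together with (4.1), they also give
$$\|(\mathbb E_{j+1}-\mathbb E_j)\Sigma_k\|_r\le C\,2^{j/2}\,2^{-(k-j)(\zeta(s)+1)}\,2^{-j(\zeta(q)+2)/r}\qquad(j<k).$$
The same bound with $j=k$ holds for $\Sigma_k-\mathbb E_k\Sigma_k$, by the $q$th moment bound for $\mu^X(W)$. At $(s,q)=(\frac12,1)$,
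$$\zeta(s)+1=\gamma^2/8>0,\qquad(\zeta(q)+2)/r-\tfrac12=\tfrac12>0.$$
Both inequalities persist for nearby $s<1/2$ and $q>1$. Summing over $j$ completes the step.

*Step 2.* Repeated dyadic cutting gives $G_{S_0}=\sum_k\bigoplus_{S\in\mathcal D_k}\mathsf K_S$, in Hilbert–Schmidt norm. For $1<a\le q$,
$$\mathbb E\sum_{\mathcal D_k}\operatorname{tr}\mathsf K_S^a\le\sum_{\mathcal D_k}\mathbb EY_S^a\lesssim2^{-k\zeta(a)}M^a .$$
The triangle inequality in the Schatten class gives $\mathbb E\operatorname{tr}G_{S_0}^a\lesssim M^a$. This bounds both $\mathbb EN$ and $\mathbb E\|G_{S_0}\|^a$.

*Step 3.* Some Cameron–Martin function equals $1$ near $\overline{S_0}$. Splitting off its Gaussian coefficient, write $e^f\mu^X=\Lambda\tilde m$ on $S_0$, with $\Lambda$ lognormal and independent of $\tilde m$. The density of $\Lambda$ is at most $C_a\lambda^{-1-a}$. The cost $\tilde\xi(\lambda)$ of the cut for $\tilde m$ vanishes when $\lambda<1/\|\tilde G\|$. For $a\in\{1,q\}$, (3.2) therefore gives
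$$\mathbb E\xi^{1/s}\le C\,\mathbb E\int\tilde\xi(\lambda)^{1/s}\lambda^{-1-a}d\lambda\le C\,\mathbb E\big[\tilde Y\|\tilde G\|^{a-1}\big]\le C\,\mathbb E\big[Y\|G_{S_0}\|^{a-1}\big]\lesssim M^a .$$
Choose $2<p<\min(3,1/s,2q)$. Then $\|\xi\|_p\lesssim M^s$. Since $\xi$ is an integer, also $\mathbb E\xi^p\le\mathbb E\xi^{1/s}\lesssim M^q$. As $s<\frac12<q/p$, a small $\varepsilon$ works. ∎

We keep these $p,q,\varepsilon$ through Section 5.

**Proposition 6.** There is a constant $c_*$ such that $R_S(f):=N_S(f)-c_*\int_Se^fd\mu^X$ satisfies $\mathbb ER\lesssim M^a$ for $|a-\frac12|\le\varepsilon$.

*Proof.* Put $b=\frac12-2\varepsilon$ and $n(f)=\mathbb EN(f)$. For real $x$, let $n(x)$ be the value at the constant function $x$. We first show that
$$n(f)-\int_{S_0}n(f(z))\,dz\lesssim M^b.\tag{4.4}$$
Since $\mathbb E\sum_{\mathcal D_k}N_S\lesssim2^{-k\zeta(q)}M^q$, we have $n(f)=\sum_k\sum_{\mathcal D_k}\mathbb E\xi_S(f)$. With $\|g\|$ the $C^1(\overline{S_0})$ norm,
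$$\mathbb E\xi(f+g)-\mathbb E\xi(f)\lesssim\|g\|e^{C\|g\|}M^b .$$
For $\|g\|>1$ this follows from Lemma 5. For $\|g\|\le1$ it follows from Cauchy–Schwarz, because the Cameron–Martin density is within $C\|g\|$ of $1$ in $L^2$.

Thus replacing $f$ by the constant $f(z)$, $z\in S$, changes $\mathbb E\xi_S$ by $\lesssim2^{-k}2^{-k(\zeta(b)+2)}M^b$. These errors are summable over all squares because $\zeta(b)>-1$. Averaging over $z\in S$ and using translation invariance proves (4.4).

For $J=2,3$, let $g_J$ be Gaussian with mean $-\gamma Q\log J$ and variance $\gamma^2\log J$, and put
$$e_J(x)=n(x)-J^2\,\mathbb En(x+g_J).$$
Lemma 5, and (4.4) applied to each subsquare, give $e_J(x)=O(\min(e^{bx},e^{qx}))$. Write $\hat e(z)=\int e(x)e^{-zx}dx$. Then $\hat e_J$ is analytic for $b<\operatorname{Re}z<q$ and bounded on closed substrips. For $1<\operatorname{Re}z<q$,
$$(1-J^{-\zeta(z)})\,\hat n(z)=\hat e_J(z).$$
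Since $\log2/\log3$ is irrational, the two prefactors vanish together only where $\zeta(z)=0$. So $\hat n$ extends to $b<\operatorname{Re}z<q$ with at most one pole, a simple one at $z=1$.

The continuous function $n-e_2$ has transform $2^{-\zeta}\hat n$. This has Gaussian decay in $\operatorname{Im}z$, since $\operatorname{Re}\zeta(x+iy)=\zeta(x)+\gamma^2y^2/2$. Shifting the inversion contour gives
$$n(x)=c_*e^x+O(e^{(1/2-\varepsilon)x}).$$
With (4.4), this proves the claim for $M\ge1$. For $M\le1$ use $\mathbb EN\lesssim M^q$. ∎

## 5. The variance and the central limit theorem

**Lemma 7.** Let $\theta$ be continuous on $C^1_{\rm loc}$, with $\theta\lesssim M^{1-\beta}$ and $\theta\lesssim M^{1+\beta}$ for some $\beta>0$. Then $\sum_k\sum_{\mathcal D_k}\mathbb E|\theta(f_S)|\lesssim M$. There is a constant $c(\theta)$ such that
$$\lim_{x\to\infty}e^{-x}\sum_k\sum_{\mathcal D_k}\mathbb E\theta(x+f_S)=c(\theta)\int_{S_0}e^f .$$

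*Proof.* Let $\mathbb E^*$ denote expectation after tilting each $L_j$ by $4e^{L_j(0)}$, which has mean one. Then $A_k$ is a Gaussian random walk with drift $-v$, where $v=(2-\gamma^2/2)\log2>0$. By the strong Markov property, its occupation times of unit intervals are bounded in $L^2$. Hence
$$\sup_x\Big\|\sum_ke^{-\beta|x+A_k|/2}\Big\|_2<\infty.\tag{5.1}$$

Put $\tilde\theta=\theta/M$, and let $z_k$ be the corner $z_S$ of the square $S\in\mathcal D_k$ containing $z$. By (4.3), the expression under the limit equals
$$\int_{S_0}\mathbb E^*\sum_k\Phi_k(x+A_k)\,dz,\qquad\Phi_k(y)=e^{f(z_k)}\,\tilde\theta\big(y+f(z_k+2^{-k}\cdot)+Z_k\big).$$
The first assertion follows from this formula for $|\theta|$, (5.1) and Cauchy–Schwarz.

By continuity and domination, $\Phi_k$ converges to $\Phi(y)=e^{f(z)}\tilde\theta(y+f(z)+Z)$ in the norm $\sup_ye^{\beta|y|/2}|\cdot|$, and $\sup_{k\ge j}\|\Phi_k-\Phi\|\to0$ in $L^2$. By (5.1), replacing $\Phi_k$ by $\Phi_j$ for all $k>j$ costs $o_j(1)$, uniformly in $x$. The terms $k\le j$ vanish as $x\to\infty$.

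Condition on $L_1,\dots,L_j$. The key renewal theorem shows that the remaining sum tends to $v^{-1}\mathbb E^*\int\Phi_j$. Letting $j\to\infty$ gives the claim, with $c(\theta)=v^{-1}\int\mathbb E^*\tilde\theta(y+Z)\,dy$. ∎

**Proposition 8.** We have $\|R\|_p\lesssim M^{1/2}$. There is $\sigma\ge0$ such that, for $\mathbf e\in\mathbb Z^2$,
$$\lim_{x\to\infty}e^{-x}\operatorname{Cov}\big(R_{S_0}(f+x),R_{S_0+\mathbf e}(f+x)\big)=\mathbf 1_{\mathbf e=0}\,\sigma^2\int_{S_0}e^f .$$

*Proof.* For $S$ of generation $k$, put
$$\bar R_S=R_S-\mathbb E_kR_S,\qquad\bar R'_S=\sum_{S'\text{ child of }S}\bar R_{S'},\qquad\eta_S=\bar R_S-\bar R_S'.$$
Then $\mathbb E_k\eta_S=0$ and $\eta_S=\xi_S-\mathbb E_kR_S+\sum\mathbb E_{k+1}R_{S'}$. By Lemma 5 and Proposition 6,
$$\|\eta\|_p\lesssim M^a\qquad(|a-\tfrac12|\le\varepsilon).\tag{5.2}$$

*A preliminary bound.* We have $\sum_{\mathcal D_k}\bar R_S\to0$ in $L^1$. For the spectral part this follows from Lemma 5, and for the mass part from martingale convergence. Thus $\bar R=\sum_k\sum_{\mathcal D_k}\eta_S$. For $\frac12<a\le\frac12+\varepsilon$, (4.2) and Lemma 4 give $\|\sum_{\mathcal D_k}\eta_S\|_p\lesssim2^{-ck}M^a$ with $c>0$. So the series converges in $L^p$, and
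$$\|\bar R\|_p\lesssim M^a\qquad(\tfrac12<a\le\tfrac12+\varepsilon).\tag{5.3}$$

*Covariances.* For $T=S+2^{-k}\mathbf e$, scaling gives a functional $\theta_{\mathbf e}$ with
$$\theta_{\mathbf e}(f_S)=\mathbb E_k[\bar R_S\bar R_T-\bar R_S'\bar R_T']=\mathbb E_k[\eta_S\bar R_T+\bar R_S\eta_T-\eta_S\eta_T].$$
It vanishes unless $S$ and $T$ touch or coincide. By (5.2) and (5.3), $\theta_{\mathbf e}\lesssim M^{1\pm\varepsilon/2}$. Covariances of the $R$'s are continuous in $f$, by the Cameron–Martin formula and $p>2$. Dominated convergence then shows that $\theta_{\mathbf e}$ is continuous.

By telescoping, the covariance for two unit squares is the sum of these terms $\mathbb E\theta(f_S)$, over all generations and all pairs $S,T$ in the respective squares. Only $O(2^k)$ squares of $\mathcal D_k$ touch $\partial S_0$. Their total contribution is $\lesssim M^{1-\varepsilon/2}$, because $\zeta(1-\varepsilon/2)>-1$. This settles the case of distinct squares. For equal squares, Lemma 7 gives the limit with $\sigma^2=\sum_{\mathbf e}c(\theta_{\mathbf e})$, and also $\operatorname{Var}R\lesssim M$.

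*The sharp $L^p$ bound.* For $M\le1$ use (5.3). For $M>1$ take $k=\lfloor\frac\varepsilon2\log_2M\rfloor$. By (5.2), generations below $k$ contribute $\lesssim4^kM^{1/2-\varepsilon}\le M^{1/2}$ to $\|\bar R\|_p$. By (4.2), Lemma 4, the variance bound and (5.3),
$$\Big\|\sum_{\mathcal D_k}\bar R_S\Big\|_p\lesssim M^{1/2}+2^{-k\zeta(pa)/p}M^a .$$
Since $\zeta(p/2)>0$, the last term is $O(M^{1/2})$ for $a$ close enough to $\frac12$. ∎

**Proposition 9.** For fixed $f$, the variables $\lambda^{-1/2}R_W(f+\log\lambda)$ converge to $\sigma$ times white noise of intensity $e^f\mu^X$, evaluated on $W$. The convergence is stable with respect to $(X_t)$ and joint over finitely many dyadic squares $W$.

*Proof.* Take a linear combination, corresponding to a step function $a$, and fix a large $k$. By (5.2) and Proposition 6, it differs by $o(1)$ in $L^1$ from $\lambda^{-1/2}\sum a_S\bar R_S$, summed over generation $k$.

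Given $\mathcal F_k$, this is a sum of centred $1$-dependent variables. By Proposition 8, its conditional variance tends to $\sigma^2\mathbb E_k\int a^2e^fd\mu^X$. We may assume $\sigma>0$ and $a\neq0$. By Proposition 8 and Lemma 4(a), the sum of the conditional $p$th moments has expectation $O(2^{-k\zeta(p/2)})$, uniformly in $\lambda$.

For a centred $1$-dependent field on $\mathbb Z^2$ whose sum has variance one, and $2<p\le3$, the Kolmogorov distance of the sum from the standard normal law is at most a constant times the sum of the $p$th absolute moments [CS, Theorem 2.6]. Apply this conditionally. Let $\lambda\to\infty$ and then $k\to\infty$, using martingale convergence. Testing against bounded $\mathcal F_j$-measurable variables gives stability. ∎

## 6. Proof of Theorem A

### Comparison with the free field

The following comparison is in the spirit of [JSW].

**Lemma 10.** Let $h$ be $h^*$ or a zero-boundary GFF on a subdomain of $\mathbb D$. On any relatively compact subdomain, the law of $\mu_h$ is at most a constant times the law of $e^g\mu^X$. Here $g$ is a smooth Gaussian field independent of $X$.

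*Proof.* Put $\Psi(x)=\int_{-\infty}^0(1-\varkappa(e^ux))\,du$. The covariance of $X$ is $-\log|x-y|+c_0+\Psi(x-y)$. The smooth kernel
$$\Psi(x)+\Psi(y)-\Psi(x-y)+\Psi(x)\Psi(y)+1+|c_0|$$
is positive definite. Add to $X$ an independent field $g_1$ with this covariance. The sum has covariance
$$-\log|x-y|+c_0+|c_0|+(1+\Psi(x))(1+\Psi(y)).$$
So $X+g_1\overset d=h+g_2$, with $g_2$ smooth, centred and independent of $h$. Let $\chi$ be a cutoff equal to one near the subdomain. By symmetry of $g_2$, the density of $h+\chi g_2$ with respect to $h$ is at least $\mathbb E\exp(-\frac12\|\chi g_2\|_\nabla^2)>0$. ∎

From now on $R_U(\lambda)=N_U(\lambda)-c_*\lambda\mu(U)$, or its heat-trace analogue. Stable convergence is preserved by integrating over $g$ and multiplying by a density. Hence Proposition 9 holds for $h$ and dyadic squares $W\Subset D$.

### Nondegeneracy

**Proposition 11.** $\sigma>0$.

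*Proof.* Work with $h^*$ and a dyadic square $U\Subset\mathbb D$. If $\sigma=0$, Propositions 6 and 8 and Lemma 10 give $\mathbb ER_U(\lambda)^2=o(\lambda)$. We contradict this using many local changes, each of which adds an eigenvalue and very little mass.

*The local change.* Write $B_t=B(0,t)$, and let $\hat\mu$ be the measure of a copy $\hat h$ of $h^*$. Choose $K$ so that for each small $r$, with probability at least $1/2$,
$$\hat\mu\text{ is $K$-regular on }B_{3/4},\qquad\hat\mu(B_{2r})\le K\hat\mu(B_r).\tag{6.1}$$
This is possible because the law of the last ratio does not depend on $r$. Choose a unit interval $I$, far enough to the left, that on (6.1) every $m=ue^x\hat\mu$ with $x\in I$ and $u\in[1,2]$ satisfies
$$\sup_y\int G_{B_{1/4}}(y,\cdot)\,dm\le\tfrac12.\tag{6.2}$$

Take $\beta$ small and then $r$ small, as specified below. Choose $T$ so that (6.1) and $T\hat\mu(B_{2r})\in[\beta,2\beta]$ hold together with positive probability. Define $\varphi$ by
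$$e^{\gamma\varphi}=1+\beta\chi_0+T\chi_1,$$
where $\chi_0,\chi_1$ are smooth cutoffs, equal to one on $B_{1/8},B_r$ and supported in $B_{1/4},B_{2r}$ respectively. Add a bound on $|(\hat h,\varphi)_\nabla|$ to the preceding conditions, obtaining an event $A$ of positive probability. On $A$, multiplying $m$ by $e^{\gamma\varphi}$ adds mass at most $C\beta$. Fix $\beta$ so that $|c_*|C\beta\le1/10$.

We claim that the change adds at least one eigenvalue in $(0,1]$, in any bounded domain containing $\mathbb D$ and for any admissible extension of $m$.

Put $\mathfrak q(v)=\int v^2dm-\mathcal E(v)$. By (6.2), this form is negative definite on $H_0^1(B_{1/4})$. Take a nonnegative subspace of maximal dimension, and subtract from its elements their $\mathfrak q$-orthogonal projections on $H_0^1(B_{1/4})$. This gives a nonnegative subspace $E$ of the same dimension, whose elements solve $-\frac12\Delta v=vm$ in $B_{1/4}$.

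Let $\Omega=\{1/16<|y|<1/8\}$. By (6.2) and Lemma 3, for $v\in E$,
$$\sup_{B_{3/32}}v^2\le4\sup_{\partial B_{3/32}}v^2\le C\int_\Omega v^2dm .$$
Take $w\in H_0^1(B_{1/16})$ equal to one on $B_r$, with $\mathcal E(w)\le C/\log(1/r)$. For real $t$, the new form satisfies
$$\mathfrak q'(v+tw)\ge-t^2\mathcal E(w)+\beta\int_\Omega v^2dm+T\int_{B_r}(v+t)^2dm\ge(c\beta-\mathcal E(w))\,t^2 .$$
For the last step, use the first integral if $\sup_{B_r}|v|\ge|t|/2$, and the second otherwise. The constant $c$ does not depend on $r$. For small $r$, therefore, $\mathfrak q'\ge0$ on $E\oplus\mathbb Rw$, which proves the claim.

The claim holds for all $u\in[1,2]$, so the heat trace increases by at least $e^{-1}-e^{-2}>1/5$. In both cases the remainder increases by at least $1/10$.

*Many changes.* Let $S$ range over the $4$-adic subsquares of $U$, with inscribed discs $B_S=B(o_S,r_S)$. Put
$$x_S=\log\lambda+\gamma h^*_{r_S}(o_S)+\gamma Q\log r_S,\qquad\hat h_S=h^*(o_S+r_S\,\cdot)-h^*_{r_S}(o_S).$$
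The pullback of $\lambda\mu$ is $e^{x_S}\mu_{\hat h_S}$. Let $A_S=\{x_S\in I,\ \hat h_S\in A\}$, and let $\varphi_S$ be $\varphi$ transported to $B_S$. Define
$$\Upsilon_S=\mathbf 1_{A_S}(h^*-\varphi_S)\,e^{(h^*,\varphi_S)_\nabla-\|\varphi\|_\nabla^2/2}-\mathbf 1_{A_S}(h^*).$$
Then $|\Upsilon_S|\le C\mathbf 1_{x_S\in I}$, and for integrable $F$,
$$\mathbb E[F\Upsilon_S]=\mathbb E\big[\mathbf 1_{A_S}\,(F(h^*+\varphi_S)-F(h^*))\big].\tag{6.3}$$
The tilt used in Lemma 7 and the renewal theorem give $\sum_S\mathbb P(x_S\in I)\asymp\lambda$. Since $x_S$ and $\hat h_S$ are independent, (6.3) yields $\mathbb E[R_U\sum\Upsilon_S]\ge c\lambda$.

Let $S'\ne S$ be no larger than $S$. By (6.3), $\mathbb E\Upsilon_S\Upsilon_{S'}=0$ unless $\overline{B_{S'}}$ meets the support of $\varphi_S$. In that case $B_{S'}\subset B_S$, so $x_{S'}-x_S$ is independent of $x_S$. The same tilt gives $\sum_{S'}\mathbb P(|x_{S'}-x_S|\le1)\le C$ over these $S'$. Hence $\mathbb E(\sum\Upsilon_S)^2\le C\lambda$. By Cauchy–Schwarz, $\mathbb ER_U^2\ge c'\lambda$, a contradiction. ∎

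### Tame sets

Let $U$ be tame, with Whitney squares $W$. For some $\alpha\in(1,1+\gamma^2/8)$ we have $\sum\ell_W^\alpha<\infty$. Fix $s<1/2$ with $\zeta(s)+2>\alpha$.

In $B(o_W,3\ell_W)$, write $h$ as a zero-boundary field plus an independent harmonic function. By comparison with $h^*$, the harmonic function has variance at most $\log(1/\ell_W)$ at $o_W$, and its rescaled gradient near $W$ has uniformly bounded exponential moments. Rescale, and apply Lemma 10, Proposition 8 and Hölder's inequality. Since $\zeta(\frac12)+2>\alpha$,
$$\mathbb E|R_W(\lambda)|\le C\sqrt\lambda\,\ell_W^\alpha.\tag{6.4}$$
By truncation, $\lambda^{-1/2}\sum_WR_W(\lambda)\to\sigma\mathcal W(U)$, stably and jointly in $U$. It remains to compare $N_U$ with $\sum N_W$.

Each $W$ has $O(2^j)$ Whitney squares $W'$ of side $2^{-j}\ell_W$. Taking expectations shows that almost surely
$$\sum_W\mu(W)^s<\infty,\qquad\sum_W\sum_{W'}\big(\mu(W')\log(2/\ell_{W'})\big)^s<\infty.\tag{6.5}$$
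Lemma 1 and Hölder's inequality now give $H_U(1/\lambda)-\sum H_W(1/\lambda)=O(\lambda^s)$. This completes the comparison for the heat trace.

For the counting function, fix $\beta>0$ with $s'=(1+2\beta)s<1/2$, and an integer $k\ge6/\beta$. Put $\tau=\lambda^{-1-\beta}$. Call $W$ *heavy* if $\mu(W)>\tau$, and *light* otherwise. By (6.5), there are $O(\tau^{-s})$ heavy squares, and the light squares have total mass $O(\tau^{1-s})$. Constants may now be random. Let $\Gamma$ be the union of the boundaries of the heavy squares.

For a dyadic segment $I\subset\partial W$, let $B_I$ be the disc of radius $|I|$ about its midpoint. Consider only segments with $|I|\le2^{-k}\ell_W$, so that $2^kB_I\Subset U$. As in (6.5),
$$\sum_W\sum_I\mu(2^kB_I)^s<\infty.$$
Bisect the segments of $\Gamma$ until $\mu(2^kB_I)\le\tau$. There are $O(\tau^{-s})$ bisections, so this covers $\Gamma$ by $O(\tau^{-s})$ discs. By admissibility, for large $\lambda$ each satisfies
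$$\lambda\sup_x\int G_{2^kB_I}(x,\cdot)\,d\mu\le C\lambda\tau\log(1/\tau)\le\lambda^{-\beta/2}.$$
Lemma 2 gives $N_U(\lambda)\le N_{U\setminus\Gamma}(\lambda+1)+O(\lambda^{s'})$.

The set $U\setminus\Gamma$ consists of the heavy squares and an open set $V_0$ containing the light ones. Write $G_{V_0}=\bigoplus_{\rm light}G_W+\mathsf K$. By (3.1) and (6.5), $\operatorname{tr}\mathsf K^s=O(1)$. Weyl's inequality for a sum of operators gives $N_{V_0}(\lambda+1)\le\sum_{\rm light}N_W(2\lambda+2)+O(\lambda^s)$. Altogether, almost surely for all large $\lambda$,
$$\sum_WR_W(\lambda)\le R_U(\lambda)\le\sum_WR_W(\lambda+1)+\sum_{\rm light}|R_W(2\lambda+2)|+O(\lambda^{s'}).\tag{6.6}$$

Every fixed square is eventually heavy, so (6.4) shows that the sum over light squares is $o(\sqrt\lambda)$ in probability. After division by $\sqrt\lambda$, the two ends of (6.6) are ordered and have the same limit law. Their difference therefore tends to zero in probability. This proves Theorem A with $c_*$ in place of $c_\gamma$. Applying (1.1) to a disc identifies $c_*=c_\gamma$. ∎

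*Proof of the Corollary.* Let $A=\{R_U(\lambda)\le K\sqrt\lambda\text{ for all }\lambda\ge\lambda_0\}$. Stable convergence gives $\mathbb P(A,\ \sigma\mathcal W(U)>K)=0$. Since $\sigma^2\mu(U)>0$, this forces $\mathbb P(A)=0$. The lower limit is treated in the same way.

By (6.4), (6.6) and Borel–Cantelli, $R_U(\lambda)=O(\lambda^{3/4+\epsilon})$ along $\lambda=j^4$. Monotonicity of $N_U$ fills the gaps, which have length $O(\lambda^{3/4})$. ∎

## 7. Proof of Theorem B

Put $\Omega=\{1/2<|x|<2\}$. Let $Pv$ denote the harmonic extension to $\mathbb D$ of $v|_{\partial\mathbb D}$.

**Definition.** An admissible measure $m$ on $B(0,2)$ is a *$\delta$-trap* if $(\mathbb D,m)$ has a Dirichlet eigenfunction $u$ with eigenvalue $\Lambda\le1$ such that, with $\nu=\Lambda m$,
$$\int u^2d\nu=1,\qquad\int_{|x|>1/4}u^2d\nu\le\delta^2,\qquad\Big|\int_{\mathbb D}(Pv)\,u\,d\nu\Big|\le\delta\|v\|_{L^2(\Omega,\nu)}.\tag{7.1}$$
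The last inequality is required for every bounded continuous solution of $-\frac12\Delta v=\omega v\nu$ in $\Omega$, for every constant $\omega$ with $|\omega|=1$.

### Traps produce localized eigenfunctions

Fix a smooth $\psi$ with values in $[0,1]$, equal to $0$ on $B_0=B(0,1/4)$ and to $1$ outside $B(0,1/2)$.

**Lemma 12.** Let $m$ be admissible on a bounded domain $D'\supset\overline{B(0,2)}$, and suppose it is a $\delta$-trap with $\delta\le1/4$. Let $N$ be the number of eigenvalues at most $6$ of $(D',\nu)$, and let $0<\eta\le1$. For $a\in[-1,1]$ outside a set of measure at most $C(N\delta^2/\eta)^{1/3}$, the measure $e^{a\psi}\nu$ on $D'$ has a normalized eigenfunction with eigenvalue at most $2$ and mass at most $\eta$ outside $B(0,1/2)$. The constant $C$ is absolute.

The usual quasimode argument requires $N\delta\ll1$, and our traps are too rare for that. The improvement to $N\delta^2\ll1$ is essential.

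*Proof.* Put $w=\delta^2$. For $0\le\operatorname{Im}a\le2$, solve
$$-\tfrac12\Delta v-e^{a\psi+iw}v\,\nu=\mathbf 1_{B_0}u\,\nu,\qquad v\in H_0^1(D').$$
The coefficient $e^{a\psi+iw}$ has positive imaginary part. By the Fredholm alternative there is a unique solution, analytic in $a$. It is bounded and continuous in space. Put $g(a)=\int_{B_0}vu\,d\nu$. Testing against $\bar v$ gives
$$\operatorname{Im}g(a)=\int\operatorname{Im}(e^{a\psi+iw})|v|^2d\nu>0.$$

At $a=i$, this gives $\int(\psi+w)|v|^2d\nu\le C|g(i)|$. Now test against $u$, extended by zero. Since $\mathcal E(v,u)=\int(v-Pv)u\,d\nu$,
$$\int_{B_0}u^2d\nu=-\int(Pv)u\,d\nu-\int(e^{i(\psi+w)}-1)vu\,d\nu .$$
The left side is at least $1/2$. By (7.1) and Cauchy–Schwarz, the right side has modulus at most $C\delta|g(i)|^{1/2}$. Thus $|g(i)|^{-1/2}\le C\delta$.

The function $\operatorname{Re}(i/g)^{1/2}$ is positive, harmonic in the strip, continuous up to its boundary, and comparable to $|g|^{-1/2}$. Integrating against harmonic measure from $i$ gives
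$$\int_{-1}^1|g(a)|^{-1/2}da\le C\delta .$$
For real $a$, let $\Lambda_j(a)$ be the eigenvalues of $e^{a\psi}\nu$. Since $\psi=0$ on $B_0$, $g(a)$ is a matrix element of the resolvent at $e^{iw}$, in a vector of norm at most one. So $\min_j|\Lambda_j(a)-1|\le|g(a)|^{-1}+w$. By Markov's inequality, for $0<t\le1/2$ some $\Lambda_j(a)$ lies within $t$ of $1$, except on a set of measure $C\delta/\sqrt t$. Necessarily $j\le N$.

Each $\log\Lambda_j$ is Lipschitz and nonincreasing. By first-order perturbation theory, for almost every $a$ its derivative is $-\int\psi\phi^2e^{a\psi}d\nu$, for a normalized eigenfunction $\phi$. By monotonicity, the set where $|\Lambda_j-1|\le t$ and this integral exceeds $\eta$ has measure at most $Ct/\eta$.

The exceptional set therefore has measure at most $C(\delta/\sqrt t+Nt/\eta)$. Take $t=(\delta\eta/N)^{2/3}$. ∎

### The probability of a trap

**Lemma 13.** For a zero-boundary GFF $h$ on $B(0,3)$, as $\delta\to0$,
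$$\mathbb P(\mu_h\text{ is a $\delta$-trap})\ge\delta^{Q^2/2-1+o(1)}.$$

*Proof.* Fix a small $\epsilon>0$; constants may depend on it. Let $r\to0$, and put $L=\log(1/r)$ and $\rho=r^{1+\epsilon}$. Fix $|z|\le1/8$, and let $z_{1,2}=z\pm2r$. All estimates are uniform in $z$.

*Step 1: a long neck ending in two heavy spots.* Define
$$\varphi(x)=Q\log_+\frac1{|x-z|\vee4r}+(Q+1)\sum_{i=1}^2\log_+\frac r{|x-z_i|\vee\rho}.$$
Then $\|\varphi\|_\nabla^2\le(Q^2+2(Q+1)^2\epsilon)L$. Let $D_i=B(z_i,\rho e^{L^{3/4}})$ for $i=1,2$, and $D_0=\mathbb D\setminus(D_1\cup D_2)$. Let $\tau$ equal $1$ on $D_1$, vanish outside $B(z_1,r)$, and interpolate logarithmically. Then $\|\tau\|_\nabla^2=O(1/L)$.

For suitable fixed $K$ and $c$, the following hold together with probability at least $1/2$:

- $\mu$ is $K$-regular on $\Omega$, $|(h,\varphi)_\nabla|\le L^{2/3}$ and $|(h,\tau)_\nabla|\le1$.
- For $y\in\{z,z_1,z_2\}$, dyadic $\ell\in[\rho/2,2]$, all $x$ and all $\theta\le1$,
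$$\mu(B(y,\ell))\ge\ell^{\gamma Q}e^{-L^{2/3}},\qquad\mu(B(y,\ell)\cap B(x,\theta\ell))\le\theta^c\ell^{\gamma Q}e^{L^{2/3}}.$$

The second item follows from the scaling facts of Section 2 and a union bound over $O(L)$ scales, since the circle averages have variance $O(L)$. Work on this event.

Put $m=e^{\gamma\varphi}\mu$ and $T=r^{-\gamma\epsilon}$. The mass of $\mathbb D$ outside the discs $B(z_i,r)$ is at most $CLe^{L^{2/3}}$. A dyadic annulus of radius $\ell\in[\rho,r]$ about $z_i$ has mass at most $C(r/\ell)^\gamma e^{L^{2/3}}$. Hence
$$m(D_i)=Te^{O(L^{2/3})}\quad(i=1,2),\qquad m(D_0)\le Te^{-cL^{3/4}}.$$

Let $t_0=\log(m(D_2)/m(D_1))=O(L^{2/3})$. For $|t-t_0|\le1$, put $m_t=e^{t\tau}m$ and $\bar m=m_t|_{\mathbb D}/m(D_2)$. The two spots have $\bar m$-masses $b=e^{t-t_0}$ and $1$. Also
$$\bar m(D_0)\le e^{-cL^{3/4}},\qquad\sup_x\bar m(B(x,\theta\rho))\le\theta^ce^{CL^{2/3}}\quad(\theta\le1).$$
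With $G=G_{\mathbb D}$, these bounds imply
$$\sup_x\int\log_+^2\frac\rho{|x-y|}\,\bar m(dy)=O(L^{4/3}),\qquad\sup_x\int_{D_0}(L+G(x,y))^2\,\bar m(dy)=o(1).\tag{7.2}$$

*Step 2: cancelling the flux.* By (7.2), the kernel $\pi G/L$ is within $o(1)$, in $L^2(\bar m\otimes\bar m)$, of the kernel equal to $1+\epsilon\mathbf 1_{i=j}$ on $D_i\times D_j$ for $i,j\in\{1,2\}$, and to zero elsewhere. On functions with values $x_1,x_2$ on the spots, this rank-two operator acts by
$$(x_1,x_2)\mapsto(\Phi+\epsilon bx_1,\ \Phi+\epsilon x_2),\qquad\Phi=bx_1+x_2 .$$
It has two distinct positive eigenvalues. The smaller has an eigenvector with $x_1>0>x_2$, and the eigenvalue equations give
$$\Phi\,(1/x_1-1/x_2)=\epsilon(1-b).$$
Thus $\Phi$ has the sign of $1-b$.

For small $r$, the second eigenvalue $\vartheta_t$ of $\pi G/L$ is therefore simple, of order one, and uniformly separated from the rest of the spectrum. Let $u_t$ be its normalized eigenfunction, with sign chosen to match the model eigenvector. The flux $\int u_t\,d\bar m$ has opposite signs at $t_0\pm1$.

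Conjugating by $e^{(t-t_0)\tau/2}$ puts these operators on a fixed Hilbert space, where their derivatives in $t$ are bounded. Because of the spectral gap, the flux is Lipschitz in $t$, uniformly in $r$. So on an interval of $t$ of length at least $cr$,
$$\Big|\int u_t\,d\bar m\Big|\le r.\tag{7.3}$$

*Step 3: decay along the neck.* Fix such a $t$ and write $u=u_t$. The eigenvalue equation, (7.2) and Cauchy–Schwarz give $\|u\|_\infty\le C$. Write
$$u(x)=\frac\pi{\vartheta_tL}\Big(G(x,z)\int u\,d\bar m+\int\big(G(x,y)-G(x,z)\big)u(y)\,\bar m(dy)\Big).$$
For $|x-z|\ge8r$ we have $G(x,z)\le CL$ and
$$|G(x,y)-G(x,z)|\le C\frac{|y-z|}{|x-z|}\Big(1+\mathbf 1_{D_0}(y)\big(L+G(x,y)\big)\Big).$$
For $|y-z|\le|x-z|/2$ this is the gradient bound for $G$. Otherwise $y\in D_0$ and it is immediate.

Let $A=\sup|x-z||u(x)|$. By (7.2) and (7.3), $A\le Cr+o(1)A$. Therefore
$$|u(x)|\le Cr/|x-z|.\tag{7.4}$$

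The eigenvalue of $u$ for $m_t$ is $\Lambda=\pi/(\vartheta_tLm(D_2))=r^{\gamma\epsilon+o(1)}$. Let $\nu=\Lambda m_t$, and let $v$ be as in the definition of a trap. We have $|Pv(y)-Pv(z)|\le C|y-z|\sup_{\partial\mathbb D}|v|$. On $\Omega$, the density of $m_t$ with respect to $\mu$ is bounded above and below. So (7.3), (7.4) and Lemma 3 give
$$\Big|\int(Pv)u\,d\bar m\Big|\le Cr\sup_{\partial\mathbb D}|v|\le Cr\Lambda^{-1/2}\|v\|_{L^2(\Omega,\nu)}.$$
Normalizing $u$ in $L^2(\nu)$ changes these bounds only by powers of $L$. Since $\gamma/2<1$, the measure $m_t$ is an $r^{1-\epsilon}$-trap.

*Step 4: probability.* Let $E_z$ be the event that $\mu$ is an $r^{1-\epsilon}$-trap and $\mu(B(z,4r))>\mu(\mathbb D)/2$. Put $\varphi_t=\varphi+t\tau/\gamma$. On the event of Step 1, $h+\varphi_t\in E_z$ for a set of $|t|\le CL^{2/3}$ of measure at least $cr$. For each $t$,
$$\mathbb P(E_z)=\mathbb E\Big[\mathbf 1_{E_z}(h+\varphi_t)\,e^{-(h,\varphi_t)_\nabla-\|\varphi_t\|_\nabla^2/2}\Big].$$
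On that event the exponent is $-\|\varphi\|^2_\nabla/2+O(L^{2/3})$. Averaging over $t$ gives
$$\mathbb P(E_z)\ge r^{1+Q^2/2+(Q+1)^2\epsilon+o(1)}.$$
The events $E_z$ are disjoint as $z$ ranges over a grid of spacing $10r$, which has order $r^{-2}$ points in $B(0,1/8)$. Sum over this grid and let $\epsilon\downarrow0$. ∎

### Counting localized eigenfunctions

We may assume that $O\Subset D$ is a square. Fix a small $\kappa>0$, and put
$$n=\lambda^{1-\kappa},\qquad\ell=n^{-1/(2-\gamma^2/2)}\le\lambda^{-1/2},\qquad\delta=\lambda^{-1/2-\kappa}.$$
Let $\varpi$ be the probability in Lemma 13. Then
$$n\varpi\ge\lambda^{(6-Q^2)/4-\kappa Q^2/2-o(1)},\tag{7.5}$$
and the exponent is positive for small $\kappa$.

If $\|g\|_\nabla^2=o(\log\lambda)$, truncating the Cameron–Martin density gives, for every fixed $A$ and uniformly over events $E$,
$$\mathbb P(h+g\in E)\le\lambda^{o(1)}\mathbb P(h\in E)+\lambda^{-A}.\tag{7.6}$$

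Consider the grid squares $S\subset O$ of side $6\ell$. In the inscribed discs $B(o_S,3\ell)$, write $h=h_S+\mathfrak h_S$. The $h_S$ are independent zero-boundary fields, independent of all the harmonic parts $\mathfrak h_S$. Call $S$ *good* if
$$|\mathfrak h_S(o_S)-\gamma\log(1/\ell)|\le(\log\lambda)^{2/3},\qquad\ell\sup_{B(o_S,5\ell/2)}|\nabla\mathfrak h_S|\le(\log\lambda)^{1/4}.$$

The Gaussian tail bound shows that the expected number of good squares is at most $n\lambda^{o(1)}$. With probability tending to one, their number is also at least $n\lambda^{-o(1)}$. To see this, bias the field by $\mu(dx)$ at $x\in S$. This shifts $\mathfrak h_S(o_S)$ by $\gamma\log(1/\ell)+O(1)$, and the rescaled gradient by $O(1)$. So the expected total mass of the squares that are not good tends to zero. By Hölder's inequality and $\mathbb E\sum\mu(S)^a\le C\ell^{\zeta(a)}$, there are then at least $\ell^{-\zeta(a)/(a-1)+o(1)}$ good squares. Let $a\downarrow1$.

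Let $\chi_S$ be $1-\psi$ transported to $B(o_S,\ell)$, and let $a_S$ be independent uniform variables on $[-1,1]$. *Mark* $S$ if it is good and the field
$$\big(h+a_S\chi_S/\gamma\big)(o_S+\ell\,\cdot)-\mathfrak h_S(o_S)$$
has a $\delta$-trap as its Liouville measure. Given the harmonic parts, good squares are marked independently. Cutting off $\mathfrak h_S-\mathfrak h_S(o_S)$ and applying (7.6) in both directions shows that each is marked with probability $\varpi\lambda^{o(1)}$. Hence, with probability tending to one, at least $n\varpi\lambda^{-o(1)}$ squares are marked.

By Theorem A, the event $\mathcal G=\{N_D(\lambda)\le\lambda^{1+\kappa/2}\}$ has probability tending to one. Say that a marked square *fails* if $\mathcal G$ holds but no eigenfunction of $D$ with eigenvalue at most $\lambda$ has mass at least $1-\lambda^{-\kappa}$ in $B(o_S,\ell/2)$.

Apply Lemma 12 to the rescaled measure of $h'=h+a\chi_S/\gamma$, with $\eta=\lambda^{-\kappa}$. In rescaled coordinates $\mu_h=e^{-a}e^{a\psi}\mu_{h'}$, so the lemma describes the eigenfunctions of $h$. In the original units, the eigenvalue of the trap is at most
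$$\ell^{-\gamma Q}e^{-\gamma\mathfrak h_S(o_S)}=n\lambda^{o(1)}=o(\lambda).$$
Thus $\mathcal G$ implies $N\le\lambda^{1+\kappa/2}$ in the lemma, and $N\delta^2/\eta\le\lambda^{-\kappa/2}$.

Let $E_a$ be the set of fields $h'$ for which $S$ is good, the rescaled measure is a trap with $N\le\lambda^{1+\kappa/2}$, and $a$ is exceptional in Lemma 12. By (7.6), Fubini's theorem and Lemma 12,
$$\mathbb P(S\text{ fails})\le\int_{-1}^1\mathbb P(h+a\chi_S/\gamma\in E_a)\,da\le\lambda^{-\kappa/6+o(1)}\,\varpi\,\mathbb P(S\text{ good})+2\lambda^{-A}.$$
Taking $A$ large, the expected number of failures is at most $n\varpi\lambda^{-\kappa/6+o(1)}$. By Markov's inequality, with probability tending to one at least $n\varpi\lambda^{-o(1)}$ marked squares carry a localized eigenfunction. With (7.5), this proves the first assertion of Theorem B.

Almost surely, for every rational square $O\Subset D$, this conclusion holds for infinitely many integers $\lambda$. A diagonal choice gives $\phi^2\mu\to\delta_x$ for any $x\in\overline D$. The eigenvalues must tend to infinity, because normalized eigenfunctions with bounded eigenvalues are uniformly bounded and $\mu$ has no atoms. ∎
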